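\documentclass[10pt,reqno]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\SDP}{SDP}
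\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ov}{ov}
\DeclareMathOperator{\Var}{Var}

\title{Limiting value and detection threshold of the semidefinite relaxation for sparse stochastic block models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study stochastic block models with $K$ balanced communities and a fixed average degree $d>1$. Our object is the largest eigenvalue of the centered adjacency matrix after the optimal traceless diagonal correction, that is, the value of the basic semidefinite relaxation. We prove that it converges, and we identify the limit by a variational problem on the Galton--Watson tree. In particular, local algorithms solve the relaxation asymptotically on Erd\H{o}s--R\'enyi graphs. We also prove that the limit departs from its Erd\H{o}s--R\'enyi value at a sharp threshold, which is given by a Green function on the tree and does not depend on $K$. For every $d>1$ this threshold lies strictly above the Kesten--Stigum threshold. Below it, the solution of the relaxation is asymptotically uncorrelated with the communities.
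\end{abstract}

\section{Introduction}\label{sec:intro}

Many large networks consist of groups of vertices that are linked more often with each other than with the rest. Deciding whether such groups exist, and finding them, is a basic task of network analysis. The task is hardest when a typical vertex has only a few neighbors.

The standard benchmark is the stochastic block model (SBM). Its $N$ vertices are divided into $K$ balanced communities, and two vertices are joined with probability $p_s$ within a community and $p_d$ across communities. We write $d$ for the average degree and $\theta=(p_s-p_d)/(p_s+(K-1)p_d)$ for the strength of the communities. When $d$ is fixed, efficient algorithms find a partition correlated with the communities as soon as $\theta>d^{-1/2}$, the Kesten--Stigum threshold (\cite{Mas14,MNS18,BLM18,AS18}). For $K=2$ this is impossible when $\theta\le d^{-1/2}$ (\cite{MNS15}).

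The spectral method tests for communities with the largest eigenvalue $\lambda_1(H)$ of the centered adjacency matrix $H$ (\cite{BS16,Lei16}). Hwang, Lee and Yang \cite{HLY20} analyzed this eigenvalue for sparse SBM whose degree grows as a power of $N$. They found the deterministic shift of the spectral edge, the Tracy--Widom limit for $d\ge N^{1/3+\epsilon}$, and a gap between the outliers and the bulk. For fixed $d$ this picture fails, because $\lambda_1(H)$ diverges and is governed by the largest degree (\cite{KS03}). One can repair the method by adding a diagonal matrix. The Bethe Hessian is one such repair (\cite{SKZ14,SZ25,DM26a,DM26b}). The repair that makes the largest eigenvalue as small as possible is given by the basic semidefinite relaxation (cf.\ \cite{DP93}):
\begin{equation}\label{eq:SDP}
\SDP(H):=\max\{\tr HX: X\succeq0,\ X_{ii}=1\}=N\min\{\lambda_1(H+V):V\text{ diagonal},\ \tr V=0\}.
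\end{equation}
Thus $\SDP(H)/N$ takes the place of the spectral edge at bounded degree. We ask where this edge lies and when the communities move it.

These questions have been studied for a decade. Gu\'edon and Vershynin \cite{GV16} showed that a semidefinite relaxation finds the communities when $d\theta^2$ is a large constant. Montanari and Sen \cite{MS16} proved that $\SDP(H)/N=2\sqrt d+o(\sqrt d)$ for Erd\H{o}s--R\'enyi graphs, and that $\SDP(H)$ detects two communities if $d\theta^2\ge1+\epsilon$ and $d\ge d_0(\epsilon)$. For fixed $d$, Fan and Montanari \cite{FM17} obtained an upper bound from the non-backtracking matrix and lower bounds from local algorithms. Their bounds are within a factor $8/9$ of each other, and they leave open whether local algorithms are optimal. Javanmard, Montanari and Ricci-Tersenghi \cite{JMR16} predicted, from an approximate cavity computation and from simulations, that the relaxation has its own phase transition slightly above the Kesten--Stigum threshold. Moitra, Perry and Wein \cite{MPW16} supported this by showing that algorithms robust to a monotone adversary cannot reach that threshold. The limiting value is known for random regular graphs \cite{MS16} and for models built from random lifts \cite{MOSW22}. Other convex programs and robust algorithms, built on non-backtracking walks, do reach the Kesten--Stigum threshold (\cite{BMR21,HHMRS26}). For \eqref{eq:SDP} itself at fixed $d$, to our knowledge, even the existence of a limit has remained open.

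In this paper we answer both questions for every $d>1$ and every $K$. We prove
\begin{enumerate}[(1)]
\item convergence of $\SDP(H)/N$, with a variational formula which shows that local algorithms are asymptotically optimal on Erd\H{o}s--R\'enyi graphs (Theorem~\ref{thm:limit}),
\item existence of a sharp threshold $\theta_c(d)$, with a formula for it (Theorem~\ref{thm:threshold}),
\item the strict inequality $\theta_c(d)>d^{-1/2}$ (Theorem~\ref{thm:gap}), and
\item a transition at the same point for the recovery of the communities (Theorem~\ref{thm:recovery}).
\end{enumerate}

The main difficulty is the upper bound in (1). The optimal diagonal correction at a vertex depends on its whole neighborhood, so the results on non-backtracking matrices used in \cite{FM17} do not apply. We replace them by a first moment estimate for a Gaussian partition function. The idea of adding Gaussian noise to a vector on a random graph, and then comparing entropies, is due to Backhausz and Szegedy \cite{BS19}. He, Huang and Wang \cite{HHW26} use it with noise built from the resolvent. Both papers concern regular graphs. To treat irregular graphs we condition on neighborhoods as in Bordenave and Caputo \cite{BC15}, and we use the weighted Bethe Hessian of \cite{WF09}. Duality on the limit tree plays a similar role in \cite{MOSW22}. The proof of (3) is close in spirit to the dimension drop of harmonic measure found by Lyons, Pemantle and Peres \cite{LPP95}.

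Section~\ref{sec:def} contains the model and the main results, and Section~\ref{sec:strategy} outlines the proofs. We prove the convergence in Section~\ref{sec:limit}, determine the threshold in Section~\ref{sec:threshold}, and compare it with the Kesten--Stigum threshold in Section~\ref{sec:gap}. Properties of the optimal correction on the tree and of its Green function are collected in Appendix~\ref{app:tree}.

\begin{remark}[Notational remark]
The letters $c$ and $C$ stand for positive constants independent of $N$, not necessarily the same at each occurrence. An event holds \emph{with high probability} if its probability tends to one as $N\to\infty$. A random term $o(1)$ tends to zero in probability. We write $i\sim j$ for adjacent vertices, $D_i$ for the degree of $i$, and $\one$ for the all-ones vector. A function on the vertices is identified with a diagonal matrix when convenient.
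\end{remark}

\section{Definition and main results}\label{sec:def}

\subsection{Models and notations}

\begin{assumption}[Balanced SBM with bounded degree]\label{assumption}
Fix $K\ge2$, $d>1$ and $\theta\in[0,1]$. The labels $\tau_1,\dots,\tau_N$ are independent and uniform on $\{1,\dots,K\}$. Given the labels, distinct vertices $i,j$ are joined independently with probability
\[
p_s=\frac{d(1+(K-1)\theta)}{N}\quad\text{if }\tau_i=\tau_j,\qquad p_d=\frac{d(1-\theta)}{N}\quad\text{if }\tau_i\ne\tau_j .
\]
We denote the adjacency matrix by $A$ and set $H:=A-\frac dN\one\one^{\mathsf T}$.
\end{assumption}

The case $\theta=0$ is the Erd\H{o}s--R\'enyi graph. A matrix $X$ is \emph{feasible} if $X\succeq0$ and $X_{ii}=1$ for all $i$.

\begin{definition}[Limit tree]
Let $T$ be the Galton--Watson tree with root $o$ and Poisson$(d)$ offspring. Declare each edge open independently with probability $\theta$, and give each open cluster an independent uniform label. This defines $(\tau_i)_{i\in T}$. Each vertex also carries an independent mark $U_i$, uniform on $[0,1]$.

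An \emph{equivariant function} $F$ is a measurable function of the isomorphism class of $(T,\tau,U,o)$. Its value when the root is moved to $j$ is denoted by $F_j$. It is \emph{local} if it depends only on a ball of fixed radius around the root. For real functions we write $\langle F,F'\rangle:=\E F_oF'_o$ and $\|F\|^2:=\langle F,F\rangle$.
\end{definition}

The limit tree satisfies the \emph{mass transport principle} \cite{AL07}: $\E\sum_jm(o,j)=\E\sum_jm(j,o)$ for every nonnegative function $m$ of the doubly rooted marked tree. In particular, a property that holds almost surely at the root holds almost surely at every vertex.

\begin{definition}[Types]
The \emph{$r$-type} of a vertex is the isomorphism class of the rooted labeled tree formed by the non-backtracking walks of length at most $r$ from it. In $T$ this is the labeled ball of radius $r$. A function of the $r$-type can be evaluated both on $T$ and on the graph.
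\end{definition}

We use the standard \emph{local convergence} of the SBM (see \cite{MNS15,BLM18}). For each $r$, all but $o(N)$ balls of radius $r$ are trees, and the proportion of vertices of each $r$-type converges in probability to the probability of that type at $o$. Since $N^{-1}\sum_iD_i\to d$, for $r\ge1$ these proportions also converge in $\ell^1$ with the weight $D_o+d$.

For a bounded equivariant function $f$ with values in $\R^k$, and an integrable equivariant function $\Lambda$, set
\begin{equation}\label{eq:forms}
\cQ(f):=\E\sum_{j\sim o}f_o\cdot f_j-d\,|\E f_o|^2,\qquad \cE_\Lambda(f):=\E\big[\Lambda_o|f_o|^2\big]-\cQ(f).
\end{equation}
The relaxation on the tree is
\begin{equation}\label{eq:s}
s(d,\theta):=\sup\{\cQ(f): k\ge1,\ f\text{ equivariant with values in the unit sphere of }\R^k\}.
\end{equation}
The optimal diagonal correction is described by the next proposition, which is proved in Appendix~\ref{app:tree}.

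\begin{proposition}\label{prop:dual}
There is an equivariant function $\Lambda=\Lambda^{(\theta)}$ of $(T,\tau)$, depending only on $T$ if $\theta=0$, with the following properties.
\begin{enumerate}[(1)]
\item We have $0\le\Lambda_o\le2(D_o+d)$ and $\E\Lambda_o=s(d,\theta)$. Moreover, $\cE_\Lambda(F)\ge0$ for every bounded equivariant $F$.
\item For every maximizing sequence $(f^n)$ in \eqref{eq:s},
\begin{equation}\label{eq:slack}
\E\Big|\Lambda_of^n_o-\sum_{j\sim o}f^n_j+d\,\E f^n_o\Big|\longrightarrow0 .
\end{equation}
\item Almost surely $\Lambda-A_T\succeq0$ on finitely supported functions on $T$, where $A_T$ is the adjacency matrix of $T$.
\end{enumerate}
Property (1) determines $\Lambda$ almost surely.
\end{proposition}

\begin{definition}[Green function]\label{def:green}
Let $p_t(i,j)$ be the increasing limit, as finite sets $V$ exhaust $T$, of the nonnegative entries of $\exp(-t(\Lambda^{(0)}-A_T)|_V)$. For $\delta>0$ set
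\[
G^\delta_{ij}:=\int_0^\infty\e^{-\delta t}p_t(i,j)\di t,\qquad \chi(\theta,\delta):=\E\sum_{j\in T}\theta^{\dist(o,j)}G^\delta_{oj}.
\]
Thus $G^\delta=(\Lambda^{(0)}+\delta-A_T)^{-1}$, taken with the Friedrichs extension, and $\|G^\delta\|\le1/\delta$.
\end{definition}

\subsection{Main results}

We begin with the limit of the corrected eigenvalue.

\begin{theorem}[Limiting value]\label{thm:limit}
Under Assumption~\ref{assumption}, $\SDP(H)/N\to s(d,\theta)$ in probability.
\end{theorem}

The functions in \eqref{eq:s} may use the hidden labels. They may also ignore them, so $s(d,\theta)\ge s(d,0)$. The second result determines when the labels help. Define
\begin{equation}\label{eq:thetac}
\theta_c(d):=\sup\{\theta\in[0,1]:\chi(\theta,\delta)<\infty\text{ for all }\delta>0\}.
\end{equation}
This number does not depend on $K$.

\begin{theorem}[Sharp threshold]\label{thm:threshold}
For every $K\ge2$ and $d>1$,
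\[
s(d,\theta)=s(d,0)\quad\text{if }\theta\le\theta_c(d),\qquad s(d,\theta)>s(d,0)\quad\text{if }\theta>\theta_c(d).
\]
\end{theorem}

The third result shows that the relaxation never attains the Kesten--Stigum threshold.

\begin{theorem}[Strict gap]\label{thm:gap}
For every $d>1$ we have $\theta_c(d)>d^{-1/2}$.
\end{theorem}

Together with Theorem~\ref{thm:threshold}, the result of \cite{MS16} quoted above gives $\sqrt d\,\theta_c(d)\to1$ as $d\to\infty$. At the other end, $\theta_c(d)=1$ for $d\le2\log2$. Indeed, $T$ is then infinite with probability at most $1/2$, so there is a centered $\pm1$-valued function that is constant on $T$. Hence $s(d,\theta)=d$ for all $\theta$.

\subsection{Applications to community detection}

A \emph{local algorithm} assigns to each vertex a unit vector $f_i\in\R^k$, computed from the unlabeled ball of a fixed radius and from independent marks. Its output is $X_{ij}=f_i\cdot f_j$.

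\begin{corollary}\label{cor:local}
Suppose that Assumption~\ref{assumption} holds.
\begin{enumerate}[(1)]
\item If $\theta\le\theta_c(d)$, then for every $\epsilon>0$ some local algorithm satisfies $\tr HX\ge\SDP(H)-\epsilon N$ with high probability.
\item If $\theta>\theta_c(d)$, this fails for all small $\epsilon$. For such $\epsilon$ the test $\SDP(H)>(s(d,0)+\epsilon)N$ distinguishes the SBM from the Erd\H{o}s--R\'enyi graph with high probability.
\end{enumerate}
\end{corollary}

We next consider the information carried by the solution, allowing it to be processed by a local linear map. Fix $r\ge0$, and let $\varphi$ be a finitely supported function on isomorphism classes of unlabeled rooted trees of depth at most $r$ with one distinguished vertex. The associated \emph{local filter} is the matrix
\[
L_{ij}:=\sum_{\omega}\varphi(\text{unlabeled $r$-type of }i,\ \omega),
\]
where $\omega$ runs over the non-backtracking walks from $i$ to $j$ of length at most $r$. The choice $r=0$, $\varphi=1$ gives $L=I$. The \emph{overlap} of $X$ with the communities is
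\[
\ov_L(X):=\frac1{N^2}\sum_{i,j}(L^{\mathsf T}XL)_{ij}\Big(\one(\tau_i=\tau_j)-\frac1K\Big).
\]

\begin{theorem}[Recovery]\label{thm:recovery}
Suppose that Assumption~\ref{assumption} holds. Let $X$ be a feasible matrix, computed from the unlabeled graph and independent randomness, such that $(\SDP(H)-\tr HX)/N\to0$ in probability.
\begin{enumerate}[(1)]
\item If $\theta<\theta_c(d)$, then $\ov_L(X)\to0$ in probability for every local filter $L$, including $L=I$.
\item If $\theta>\theta_c(d)$, there are $c>0$ and finitely many local filters, depending only on $K,d,\theta$, such that $\max_L\ov_L(X)\ge c$ with high probability.
\end{enumerate}
\end{theorem}

On the nonempty interval $d^{-1/2}<\theta<\theta_c(d)$, therefore, efficient algorithms find a partition correlated with the communities, while the solution of \eqref{eq:SDP} has vanishing overlap with them.

\begin{remark}
Our results concern the leading order of $\SDP(H)$ and not its fluctuations. We do not obtain a closed form for $\theta_c(d)$, and we do not prove the expansion $\sqrt d\,\theta_c(d)\approx1+1/(8d)$ suggested in \cite{JMR16}, where the constraint $X\one=0$ replaces the centering. We also do not show that $L=I$ suffices in Theorem~\ref{thm:recovery}(2).
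\end{remark}

\section{Strategy and outline of the proof}\label{sec:strategy}

\subsection{Limiting value}

The lower bound follows by running a nearly optimal local function on the graph. For the upper bound we must show that $\Lambda-H$ is almost nonnegative on vectors with bounded entries, where $\Lambda$ is now a local approximation of $\Lambda^{(\theta)}$. Such a vector is the sum of a function of the types and a remainder $\xi$ with mean zero on every type. Proposition~\ref{prop:dual}(1) controls the first part.

For the remainder we consider the Gaussian field whose inverse covariance is $\Lambda+\delta-A$. A suitably restricted partition function of this field agrees with its first moment up to a factor $\e^{o(N)}$. Translating the field by $\epsilon\xi$ changes its energy by $\epsilon^2\xi^{\mathsf T}(\Lambda+\delta-A)\xi/2$. Since $\xi$ has mean zero on every type, allowing this translation increases the logarithm of the first moment by only $O(\epsilon^4N)$. So the quadratic form cannot be negative of order $N$.

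\subsection{Sharp threshold}

By \eqref{eq:slack}, the equality $s(d,\theta)=s(d,0)$ holds exactly when $\cE_{\Lambda^{(0)}}$ stays nonnegative on functions of the labels. The correlations of every centered local function are $O(\theta^{\dist})$, and the label at the root attains this rate. Since $p_t\ge0$, it suffices to test this one function, and this leads to $\chi$.

\subsection{Comparison with the Kesten--Stigum threshold}

The sphere of radius $n$ in $T$ has $d^n$ vertices on average, and $\sum_j(G^\delta_{oj})^2\le\delta^{-2}$. The Schwarz inequality then gives $\theta_c(d)\ge d^{-1/2}$. Equality would require the correlations of the Gaussian field to decay by the same factor $d^{-1/2}$ at each step of a typical long path. Using \eqref{eq:slack}, we find a finite pattern in $T$ on which this is impossible, whatever the rest of the tree looks like. A typical path meets the pattern with positive frequency, so the Schwarz inequality loses an exponential factor.

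\section{Proof of Theorem \ref{thm:limit}}\label{sec:limit}

In this section, $\Lambda$ is any equivariant function of $(T,\tau)$ such that
\begin{equation}\label{eq:admissible}
0\le\Lambda_o\le2(D_o+d),\qquad \Lambda-A_T\succeq0\quad\text{almost surely}.
\end{equation}
For a given radius $R\ge2$, we write $\wh\Lambda$ for the conditional expectation of $\Lambda_o$ given the $R$-type. Let $P_r$ be the orthogonal projection of $\R^N$ that averages over the vertices of each $r$-type.

\subsection{Vectors orthogonal to the types}

\begin{lemma}\label{lem:key}
Suppose that \eqref{eq:admissible} holds and fix $\eta>0$. For every sufficiently large $R$, with high probability,
\[
\xi^{\mathsf T}(\wh\Lambda-A)\xi\ge-\eta N\qquad\text{for all }\xi\in[-1,1]^N\text{ with }P_R\xi=0 .
\]
\end{lemma}

For a graph with edge weights $x_e\in[0,1)$, define the symmetric matrix $M[x]$ by
\begin{equation}\label{eq:M}
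y^{\mathsf T}M[x]y=|y|^2+\sum_{e=\{i,j\}}\frac{x_e^2y_i^2+x_e^2y_j^2-2x_ey_iy_j}{1-x_e^2}.
\end{equation}
We will use the Mehler kernel
\[
\kappa_x(a,b):=\frac1{\sqrt{1-x^2}}\exp\Big(-\frac{x^2a^2+x^2b^2-2xab}{2(1-x^2)}\Big).
\]
If $Y$ and $Y'$ are independent Gaussians with unit variance and means $u$ and $u'$, then
\begin{equation}\label{eq:mehler}
\E\kappa_x(Y,Y')=\e^{xuu'} .
\end{equation}

\begin{proof}[Proof of Lemma \ref{lem:key}]
We work with the multigraph in which a pair with edge probability $p$ carries a Poisson number of edges with mean $p/(1-p)$, and each vertex carries a Poisson number of loops with mean $p_s/(2-2p_s)$. It has the same local limit. Given the labels, it is simple with probability at least $c$, and conditioned on this it is the SBM. It thus suffices to prove the lemma for the multigraph.

\emph{Step 1: local weights.} Choose $\delta>0$ and $\Delta\ge1$ with $\delta+4\E[(D_o+d)\one(D_o>\Delta)]\le\eta/4$. Let $g_i$ and $x_{ij}$ be the equivariant weights of Lemma~\ref{lem:bethe} for these parameters.

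For a half-edge $h$, let $v(h)$ be its vertex and $\bar h$ its partner. Let $t_r(h)$ be the class of the rooted labeled tree of non-backtracking walks of length at most $r$ from $v(h)$ that do not start with $h$. The \emph{color} of $h$ is $(t_{R-1}(h),t_{R-1}(\bar h))$. The $R$-type of a vertex determines how many half-edges of each color it has.

As $R\to\infty$, types and colors generate the $\sigma$-fields of the labeled tree rooted at a vertex and at an edge, respectively. By martingale convergence, we can choose a function $\wh g$ of the $R$-type and a symmetric function $\wh x$ of the color that converge in probability to $g$ and $x$ and obey the same bounds. We can also require $\wh x$ to vanish outside a finite symmetric set of \emph{active} colors, each of which has positive probability and both endpoint degrees at most $\Delta$. The active edges of the graph then number at most $\Delta N/2$.

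Put $M:=M[\wh x]$ on the graph. By Lemma~\ref{lem:bethe} and local convergence, for large $R$ we have with high probability
\begin{equation}\label{eq:l1}
\sum_{i,j}\big|(\wh g^{-1/2}M\wh g^{-1/2}-\wh\Lambda+A)_{ij}\big|\le\eta N/2 .
\end{equation}
The matrix $\wh g^{-1/2}$ is bounded uniformly in $R$ and commutes with $P_R$. It therefore suffices to show that, for each $\epsilon\in(0,1)$ and all large $R$, with high probability
\begin{equation}\label{eq:goal}
\xi^{\mathsf T}M\xi\ge-7\Delta\epsilon^2N\qquad\text{for all }\xi\in[-1,1]^N\text{ with }P_R\xi=0 .
\end{equation}

\emph{Step 2: an approximate inverse.} On the tree, the spectrum of $M[x]$ lies in an interval $[c,1/c]$, and $M[x]^{-1}$ has unit diagonal. Let $\phi(t)=1/t$ on this interval, extended continuously by constants outside it. The norm of $M$ is bounded uniformly in $N$ and $R$. Approximating continuous functions by polynomials, and letting $N\to\infty$ and then $R\to\infty$, we obtain in probability
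\[
\frac1N\sum_i|\phi(M)_{ii}-1|\to0,\qquad\frac1N\tr M\phi(M)\to1,\qquad\frac1N\log\det\phi(M)\to-\E(\log M[x])_{oo}.
\]
By \eqref{eq:det}, the last limit is also the limit of $N^{-1}\sum_e\log(1-\wh x_e^2)$. Let $\Sigma$ be $\phi(M)$ rescaled to have unit diagonal. Its spectrum lies in $[c^2,c^{-2}]$. For large $R$, with high probability,
\begin{equation}\label{eq:defect}
\mathcal R:=\tr M\Sigma-N-\log\det\Sigma+\sum_e\log(1-\wh x_e^2)\le\epsilon^4N .
\end{equation}
We now fix such an $R$.

\emph{Step 3: conditioning on the colors.} Order the half-edges at each vertex uniformly at random. Given the labels and the degrees, the probability of a matching of the half-edges is proportional to $\prod_ep_e/(1-p_e)$, where $p_e\in\{p_s,p_d\}$ is the edge probability of $e$.

Call a matching \emph{compatible} if it pairs the half-edges of color $(t,t')$ with those of color $(t',t)$. Every compatible matching reproduces the same colors. Indeed, $t_r(h)$ is determined by the label of $v(h)$ and by the trees $t_{r-1}$ of the partners of the other half-edges at $v(h)$, so induction on $r\le R-1$ shows that $t_r(h)$ is unchanged. A color contains the labels of both endpoints, so all compatible matchings have the same weight. Given the labels and the colors, the matching is therefore uniform among the compatible ones. With high probability, each active color has at least $cN$ half-edges.

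\emph{Step 4: the first moment.} Choose a partition of $\R$ into finitely many intervals and, for each value $x$ of $\wh x$, a symmetric function $k_x$ that is constant on products of these intervals, such that
\begin{equation}\label{eq:step}
\e^{k_x}\le\kappa_x+\epsilon^4,\qquad\E k_x(Y,Y')\ge\E\log\kappa_x(Y,Y')-\epsilon^4 .
\end{equation}
The second inequality is required whenever $Y$ and $Y'$ are Gaussians with unit variance and means in $[-1,1]$, independent or not. For instance, let $k_x$ be the infimum of $\log\kappa_x$ on each cell of a fine grid in a large square, and $\log\epsilon^4$ outside the square.

For $y\in\R^N$ and an active color $\alpha$, let $\mu_\alpha$ be the empirical law of the interval containing $y_{v(h)}$, as $h$ runs over the half-edges of color $\alpha$. Write $\bar\alpha$ for the reversed color. Let $\cY$ be the set of $y$ such that
\[
\iint\exp(k_{\wh x(\alpha)})\di\mu_\alpha\di\mu_{\bar\alpha}\le1+3\epsilon^4\qquad\text{for all active }\alpha .
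\]
This set depends on the colors but not on the matching. With $\nu$ the standard Gaussian measure on $\R^N$, define
\[
\mathcal Z:=\int_{\cY}\exp\Big(\sum_{e=\{i,j\}\text{ active}}k_{\wh x_e}(y_i,y_j)\Big)\nu(\mathrm dy).
\]

Fix $y\in\cY$ and one compatible matching. Give each half-edge of an active color $\alpha$ an independent interval with law $\mu_\alpha$. The integrand then has expectation at most $(1+3\epsilon^4)^{\Delta N/2}$. By Stirling's formula, the empirical laws of these intervals equal the $\mu_\alpha$ with probability at least $N^{-C}$. Conditioned on this event, the intervals are a uniform rearrangement of the original ones within each color, which has the same effect as a uniform compatible matching. So the conditional expectation of $\mathcal Z$ given the labels and colors is at most $N^C(1+3\epsilon^4)^{\Delta N/2}$. By Markov's inequality, with high probability,
\begin{equation}\label{eq:Zupper}
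\log\mathcal Z\le2\Delta\epsilon^4N .
\end{equation}

\emph{Step 5: translating the field.} Fix a graph for which the events above hold, and any $\xi$ as in \eqref{eq:goal}. Let $Y$ be Gaussian with mean $\epsilon\xi$ and covariance $\Sigma$. Denote its law by $\nu'$ and the expectation over $Y$ by $\bE$.

The Hadamard powers of $\Sigma$ have norm at most $\|\Sigma\|$. The Hermite expansion thus gives $\Var\sum_i\varphi_i(Y_i)\le\|\Sigma\|\sum_i\Var\varphi_i(Y_i)$ for bounded functions $\varphi_i$. Hence $\mu_\alpha-\bE\mu_\alpha\to0$ in probability, uniformly in $\xi$. Since $P_R\xi=0$, the sum of $\xi_{v(h)}$ over the half-edges of any color vanishes. By \eqref{eq:step}, \eqref{eq:mehler} and the bound $\e^t\le1+t+t^2$ for $|t|\le1$,
\[
\iint\exp(k_{\wh x(\alpha)})\di(\bE\mu_\alpha)\di(\bE\mu_{\bar\alpha})\le\epsilon^4+\operatorname*{avg}_{h,h'}\exp\big(\wh x(\alpha)\epsilon^2\xi_{v(h)}\xi_{v(h')}\big)\le1+2\epsilon^4 ,
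\]
where $h$ and $h'$ run over the colors $\alpha$ and $\bar\alpha$. Thus $\nu'(\cY)\to1$ uniformly in $\xi$.

Set $W:=\sum_{e\text{ active}}k_{\wh x_e}(Y_i,Y_j)-\log\frac{\mathrm d\nu'}{\mathrm d\nu}(Y)$. Then $\mathcal Z=\bE[\e^W\one(Y\in\cY)]$ and $\bE W^2\le CN^2$. Jensen's inequality, conditionally on $Y\in\cY$, gives $\log\mathcal Z\ge\bE W-o(N)$. Since $\tr\Sigma=N$,
\begin{align*}
\bE\sum_e\log\kappa_{\wh x_e}(Y_i,Y_j)&=-\frac12\Big(\sum_e\log(1-\wh x_e^2)+\tr M\Sigma-N+\epsilon^2\xi^{\mathsf T}(M-I)\xi\Big),\\
\bE\log\frac{\mathrm d\nu'}{\mathrm d\nu}(Y)&=\frac12\big(\epsilon^2|\xi|^2-\log\det\Sigma\big).
\end{align*}
Using \eqref{eq:step}, we conclude that
\[
\log\mathcal Z\ge-\frac12\big(\mathcal R+\epsilon^2\xi^{\mathsf T}M\xi\big)-\frac12\Delta\epsilon^4N-o(N).
\]
Comparison with \eqref{eq:defect} and \eqref{eq:Zupper} proves \eqref{eq:goal}.
\end{proof}

\subsection{Comparison with the tree}

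For a feasible $X$, let $\gamma$ be a centered Gaussian vector with covariance $X$. From now on, $\bE$ denotes the expectation over $\gamma$ only. Let $f^r$ be the function of the $r$-type whose values are those of $P_r\gamma$, and which is zero on types absent from the graph. We regard $f^r$ as a random bounded local function on the tree. Each of its values has variance at most one. Hence, for every bounded function $F$ of the $r$-type, local convergence gives
\begin{equation}\label{eq:transfer}
\bE\|f^r\|^2\le1,\qquad\bE\langle f^r,F\rangle^2=\frac1{N^2}\sum_{i,j}X_{ij}F_iF_j+o(1),
\end{equation}
uniformly in $X$.

\begin{proposition}\label{prop:compare}
Suppose that \eqref{eq:admissible} holds. For all $\eta>0$ and $r_0$ there is $r_1$ such that the following holds with high probability. For every feasible $X$ there is $r\in[r_0,r_1]$ with
\[
\frac1N\tr HX\le\E\Lambda_o-\bE\,\cE_\Lambda(f^r)+\eta .
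\]
\end{proposition}

\begin{proof}
Set $q(y,y'):=N^{-1}y^{\mathsf T}(\wh\Lambda-H)y'$, $q(y):=q(y,y)$ and $|y|_*^2:=N^{-1}\sum_i(D_i+d)y_i^2$. Then $|q(y,y')|\le3|y|_*|y'|_*$. The projections $P_r$ with $r\ge1$ are also orthogonal for $|\cdot|_*$. With high probability $\bE|\gamma|_*^2\le3d$ for all feasible $X$.

Let $\gamma^B$ be $\gamma$ with its entries clipped to $[-B,B]$. The entries of $\gamma$ are standard Gaussians, so we can choose $B$, independently of $X$, $R$ and $r$, such that
\[
\bE\big|q((I-P_r)\gamma)-q((I-P_r)\gamma^B)\big|\le\eta/4 .
\]
Choose $R\ge r_0$ so large that $\E|\Lambda_o-\wh\Lambda_o|\le\eta/8$ and that Lemma~\ref{lem:key} applies with $\eta/(16B^2)$ in place of $\eta$. For $r\ge R$, the vector $(I-P_r)\gamma^B$ has entries in $[-2B,2B]$, is annihilated by $P_R$, and is orthogonal to $\one$. Hence
\begin{equation}\label{eq:rem}
\bE q((I-P_r)\gamma)\ge-\eta/2 .
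\end{equation}

The vector $(\wh\Lambda-H)P_r\gamma$ is a function of the $(r+1)$-type, so
\[
q(P_r\gamma,(I-P_r)\gamma)=q(P_r\gamma,(P_{r+1}-P_r)\gamma).
\]
We have $\sum_{r\ge1}\bE|(P_{r+1}-P_r)\gamma|_*^2\le3d$. If $r_1$ is large, the expectation of this cross term is therefore at most $\eta/8$ in absolute value for some $r\in[R,r_1]$. For this $r$, \eqref{eq:rem} gives
\[
\frac1N\big(\tr\wh\Lambda-\tr HX\big)=\bE q(\gamma)\ge\bE q(P_r\gamma)-\frac{3\eta}4 .
\]
The covariances of the values of $f^r$ are bounded by one. Local convergence thus gives $N^{-1}\tr\wh\Lambda=\E\Lambda_o+o(1)$ and $\bE q(P_r\gamma)=\bE\,\cE_{\wh\Lambda}(f^r)+o(1)$, uniformly in $X$. Replacing $\wh\Lambda$ by $\Lambda$ in the last expression costs at most $\eta/8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Apply Proposition~\ref{prop:compare} with $\Lambda=\Lambda^{(\theta)}$. By Proposition~\ref{prop:dual}(1), we get $\SDP(H)/N\le s(d,\theta)+\eta$ with high probability.

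For the lower bound, every $f$ in \eqref{eq:s} is a limit in probability of local functions with values in the sphere, and $\cQ$ is continuous under bounded convergence in probability. So we may take $f$ local. Evaluate it on the graph, using the true labels and independent marks, and use a fixed unit vector at vertices whose ball is not a tree. The matrix $X_{ij}=f_i\cdot f_j$ is feasible. By local convergence and Chebyshev's inequality for the marks, $N^{-1}\tr HX\to\cQ(f)$ in probability.
\end{proof}

\section{Proof of Theorem \ref{thm:threshold} and Theorem \ref{thm:recovery}}\label{sec:threshold}

In this section and the next, $\Lambda=\Lambda^{(0)}$. We abbreviate $\cE=\cE_\Lambda$, where the expectations in \eqref{eq:forms} are taken with the parameter $\theta$.

\subsection{Preliminaries}

Call an equivariant function $F$ \emph{centered} if $\E[F_o\mid T]=0$. Since $\Lambda$ is a function of $T$,
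\begin{equation}\label{eq:split}
\cE(F+F')=\cE(F)+\cE(F')\quad\text{if $F'$ is centered and $\E[F_iF'_j\mid T]=0$ for all $i,j$}.
\end{equation}
The law of $T$ does not depend on $\theta$, so Proposition~\ref{prop:dual}(1) shows that $\cE\ge0$ on bounded functions of $T$. Therefore, for bounded $F$,
\begin{equation}\label{eq:center}
\cE(F)\ge\cE\big(F-\E[F\mid T]\big).
\end{equation}

Suppose that $F$ is bounded and centered, and depends on the labels and marks only in the ball of radius $r$. If $\dist(o,j)>2r$ and some edge on the path between the two balls is closed, then $F_o$ and $F_j$ are conditionally independent and still have mean zero. Hence
\begin{equation}\label{eq:cov}
\big|\E[F_oF_j\mid T]\big|\le C\vartheta^{\dist(o,j)}
\end{equation}
for every positive $\vartheta\ge\theta$.

Let $\bS_\Delta$ be the operator $(\bS_\Delta F)_o=\one(D_o\le\Delta)(\Lambda_oF_o-\sum_{j\sim o}F_j)$, acting on the square integrable centered functions that vanish when $D_o>\Delta$. It is bounded, and it is self-adjoint by mass transport. For a bounded centered $F$, put $F^\Delta:=F\one(D_o\le\Delta)$. Then $\langle F^\Delta,\bS_\Delta F^\Delta\rangle=\cE(F^\Delta)$, which tends to $\cE(F)$ as $\Delta\to\infty$. Expanding the exponential gives
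\begin{equation}\label{eq:heat}
\langle F^\Delta,\e^{-t\bS_\Delta}F^\Delta\rangle=\E\sum_jp^\Delta_t(o,j)\,\E[F_oF_j\mid T].
\end{equation}
Here $p_t^\Delta$ is defined as $p_t$, using only vertices of degree at most $\Delta$. It is nonnegative and increases to $p_t$.

\begin{lemma}\label{lem:positive}
Let $F$ be bounded and centered. Suppose that \eqref{eq:cov} holds for some $\vartheta$ with $\chi(\vartheta,\delta)<\infty$ for all $\delta>0$. Then $\cE(F)\ge0$.
\end{lemma}

\begin{proof}
The Laplace transform of \eqref{eq:heat} at any $\delta>0$ is at most $C\chi(\vartheta,\delta)$, which is finite. So the spectral measure of $\bS_\Delta$ at $F^\Delta$ gives no mass to $(-\infty,0)$. Thus $\cE(F^\Delta)\ge0$, and we let $\Delta\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:threshold}}

Fix $\theta\in(0,1]$. We show that the following are equivalent:
\begin{enumerate}[(a)]
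\item $s(d,\theta)=s(d,0)$;
\item $\cE(F)\ge0$ for all bounded equivariant $F$;
\item $\chi(\theta,\delta)\le1/\delta$ for all $\delta>0$;
\item $\chi(\theta,\delta)<\infty$ for all $\delta>0$.
\end{enumerate}

Assume (a). There is a maximizing sequence for $s(d,0)$ that uses only $(T,U)$, and it is also maximizing for $s(d,\theta)$. By \eqref{eq:slack}, $\Lambda^{(\theta)}=\Lambda^{(0)}$, which gives (b). Conversely, (b) applied to each coordinate gives $\cQ(f)\le\E\Lambda_o=s(d,0)$ for every $f$ in \eqref{eq:s}, and hence (a).

Assume (b), so that $\bS_\Delta\succeq0$. Take $F_o=\psi(\tau_o)$, where $\psi$ has mean zero and variance one. Then $\E[F_oF_j\mid T]=\theta^{\dist(o,j)}$, and the left side of \eqref{eq:heat} is at most one. Letting $\Delta\to\infty$ and taking the Laplace transform gives (c). Clearly (c) implies (d).

Assume (d). By \eqref{eq:center}, \eqref{eq:cov} and Lemma~\ref{lem:positive}, we have $\cE(F)\ge0$ for all bounded local $F$. Bounded convergence gives (b).

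The function $\chi$ is increasing and left continuous in $\theta$, and (c) holds at $\theta=0$. So the set of $\theta$ satisfying (c) is a closed interval, which by \eqref{eq:thetac} is $[0,\theta_c(d)]$. \qed

\begin{proof}[Proof of Corollary \ref{cor:local}]
The law of $(T,U)$ does not depend on $\theta$. By the proof of the lower bound in Theorem~\ref{thm:limit}, the supremum of the limiting values of $N^{-1}\tr HX$ over local algorithms is therefore $s(d,0)$ for every $\theta$. Now apply Theorems~\ref{thm:limit} and~\ref{thm:threshold}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:recovery}}

For $a=1,\dots,K$, let $\psi^a_i:=\one(\tau_i=a)-1/K$. Then
\begin{equation}\label{eq:ov}
\ov_L(X)=\frac1{N^2}\sum_{a=1}^K(L\psi^a)^{\mathsf T}X(L\psi^a),
\end{equation}
and each $L\psi^a$ is a bounded centered function of the $r$-type for some $r$.

\begin{proof}[Proof of part (1)]
Fix $\vartheta\in(\theta,\theta_c)$, and let $\chi_\infty(\delta)$ be the contribution of infinite trees to $\chi(\vartheta,\delta)$. We first claim that
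\begin{equation}\label{eq:noatom}
\delta\chi_\infty(\delta)\to0\qquad\text{as }\delta\downarrow0 .
\end{equation}
The operator $\delta G^\delta$ converges strongly to the projection on the $\ell^2$-kernel of $\Lambda-A_T$. All entries of $G^\delta$ are positive, so by the Perron--Frobenius theorem this kernel is trivial or is spanned by a positive unit vector $u$. In the second case, let every vertex send mass $u_j^2$ to each $j$. The root sends mass one, and on an infinite tree it receives infinite mass. By mass transport, the kernel is thus trivial on almost every infinite tree.

By dominated convergence, the contribution of each sphere $\{j:\dist(o,j)=n\}$ to $\delta\chi_\infty(\delta)$ tends to zero. By (c) at $\theta_c$, this contribution is at most $(\vartheta/\theta_c)^n$. This proves \eqref{eq:noatom}.

Let $F=L\psi^a$, $F^\infty:=F\one(|T|=\infty)$ and $F^{>m}:=F\one(|T|>m)$. We have $\bS_\Delta\succeq0$ by (b). Apply the Schwarz inequality for the form $\bS_\Delta+\delta$ to the truncations of $f-\E[f\mid T]$ and $F^\infty$, and let $\Delta\to\infty$. With \eqref{eq:center}, \eqref{eq:cov} and \eqref{eq:heat}, this gives
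\[
\langle f,F^\infty\rangle^2\le C\chi_\infty(\delta)\big(\cE(f)+\delta\|f\|^2\big)
\]
for every bounded $f$.

The function $F^{>m}$ depends only on the $r_0$-type for some $r_0$. We apply Proposition~\ref{prop:compare} with this $r_0$ and $\eta=\delta$. Since $N^{-1}\tr HX\to\E\Lambda_o$, with high probability $\bE\,\cE(f^r)\le2\delta$. By \eqref{eq:transfer},
\begin{equation}\label{eq:large}
\frac1{N^2}\sum_{i,j}X_{ij}F^{>m}_iF^{>m}_j\le C\delta\chi_\infty(\delta)+C\,\P(m<|T|<\infty)+o(1),
\end{equation}
where $C$ does not depend on $\delta$ or $m$.

It remains to treat $F':=F-F^{>m}$. On the graph, $F'_i$ vanishes unless the component of $i$ has at most $m$ vertices. Fix $i\ne j$. The probability that this component is so small and contains $j$ is $O(m/N)$. On the remaining event with a small component, apply a permutation of $\{1,\dots,K\}$ to the labels in the component of $i$. This leaves the probability of each present edge unchanged. When all communities have size $N/K+O(N^{2/3})$, it changes the number of pairs with equal labels by $O(mN^{2/3})$. It thus changes the probability of the labeled graph by a factor $1+o(1)$.

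The permutation does not affect $X_{ij}F'_j$, and the average of $F'_i$ over all permutations is zero. Hence $\E X_{ij}F'_iF'_j=o(1)$ uniformly in $i\ne j$. The nonnegative quantity $N^{-2}\sum_{i,j}X_{ij}F'_iF'_j$ therefore tends to zero in probability. Since $X\succeq0$, we can combine this with \eqref{eq:large}. Letting $\delta\downarrow0$ and $m\to\infty$ shows that each term of \eqref{eq:ov} tends to zero.
\end{proof}

\begin{proof}[Proof of part (2)]
Let $\eta:=(s(d,\theta)-s(d,0))/4>0$. Proposition~\ref{prop:compare} with $\Lambda=\Lambda^{(0)}$ shows that, with high probability, $\bE\,\cE(f^r)\le-2\eta$ for some $r\in[1,r_1]$. Let $f$ be $f^r$ set to zero on types with more than $n$ vertices. The values of $f^r$ have variance at most one, so $\bE\,\cE(f)\le-\eta$ if the constant $n$ is large.

Given $T$, write $f_o=\E[f_o\mid T]+f'_o+f''_o$, where $f'_o$ is the conditional orthogonal projection of $f_o$ on the span of the $\psi^a_j$ with $\dist(o,j)\le r$. This projection commutes with the automorphisms of the ball. So $f'$ is the orthogonal projection of $f^r$ on the space spanned by the functions $L\psi^a$, where $L$ runs over the filters of radius $r$ supported on trees with at most $n$ vertices. This space is spanned by a finite set $\mathcal F_r$ of such functions.

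By construction $\E[f''_o\mid T,\tau_j]=0$ for all $j$ in the ball, and by the Markov property of the labels this holds for all $j\in T$. It follows that $\E[f'_if''_j\mid T]=0$ for all $i,j$. Conditioning on a label that separates the two balls also gives $\E[f''_of''_j\mid T]=0$ for $\dist(o,j)>2r$. So $f''$ satisfies \eqref{eq:cov} with any $\vartheta\in(0,1/d)$, for which $\chi(\vartheta,\delta)<\infty$. By \eqref{eq:split}, \eqref{eq:center} and Lemma~\ref{lem:positive},
\[
\cE(f)\ge\cE(f')\ge-C\sum_{F\in\mathcal F_r}\langle f^r,F\rangle^2 .
\]
Taking $\bE$ and using \eqref{eq:transfer} and \eqref{eq:ov}, we find that one of the filters appearing in $\mathcal F_1,\dots,\mathcal F_{r_1}$ has overlap at least $c$.
\end{proof}

\section{Proof of Theorem \ref{thm:gap}}\label{sec:gap}

Since $\chi$ is decreasing in $\delta$, Theorem~\ref{thm:gap} follows from the next estimate. Note that the rate $c$ does not depend on $\delta$.

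\begin{proposition}\label{prop:decay}
There are $c,C,\delta_0>0$, depending only on $d$, such that for all $\delta\in(0,\delta_0]$ and $n\ge0$,
\[
\E\sum_{j:\,\dist(o,j)=n}G^\delta_{oj}\le\frac C\delta\,\e^{-cn}d^{n/2}.
\]
\end{proposition}

We drop $\delta$ from the notation. We use $g_i=G_{ii}$ and $\zeta_{ij}=G_{ij}/G_{ii}$ for $i\sim j$, together with the identities of Lemma~\ref{lem:green}. Set
\[
\varrho(u,v):=\frac{G_{uv}^2}{G_{uu}G_{vv}}=\prod\zeta_{ij}\zeta_{ji},
\]
where the product runs over the edges $\{i,j\}$ of the path from $u$ to $v$.

\subsection{A finite obstruction}

An \emph{$(\ell,k)$-pattern} is a path $u',u,w_1,\dots,w_{\ell-1},v,v'$ in $T$ such that $u',u,v,v'$ have degree three, and each $w_i$ has exactly $k$ neighbors off the path, all of them leaves.

\begin{lemma}\label{lem:pattern}
There are $\ell\ge2$, $k\ge0$ and $\beta_0,\delta_0>0$ such that the following holds almost surely. For every $\delta\le\delta_0$ and every $(\ell,k)$-pattern, one of the numbers
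\begin{equation}\label{eq:three}
|\varrho(u',u)-d^{-1}|,\qquad|\varrho(u,v)-d^{-\ell}|,\qquad|\varrho(v,v')-d^{-1}|
\end{equation}
is at least $\beta_0$.
\end{lemma}

\begin{proof}
Take a maximizing sequence $(f^n)$ for $s(d,0)$. After passing to a subsequence, $d\,|\E f^n_o|$ converges to a number $b\ge0$, and the expression inside \eqref{eq:slack} tends to zero almost surely at every vertex.

\emph{Case 1: $b=0$.} Then $\Lambda_i\le D_i$ for all $i$. Take $k=0$. Along the path from $u$ to $v$, \eqref{eq:rec} shows that the last factor $\zeta$ is at least $1/(3+\delta)$. Each earlier factor is at least $1/(2+\delta-\zeta')$, where $\zeta'$ is the factor after it. At $\delta=0$ the resulting lower bounds are $1/3,3/5,5/7,\dots$, with product $1/(2\ell+1)$. The same holds in the opposite direction. Choose $\ell$ with $(2\ell+1)^{-2}\ge3d^{-\ell}$. Then $\varrho(u,v)\ge2d^{-\ell}$ for all small $\delta$.

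\emph{Case 2: $b>0$.} Take $\ell=2$ and $\delta_0=1$, and write $w=w_1$. We pass to a limit point of the Gram matrix of the finitely many vectors involved. This gives unit vectors $f_i$ and a vector $y$ with $|y|=b$ such that
\[
\Lambda_lf_l=f_w-y\quad\text{for each leaf }l\text{ at }w,\qquad\Lambda_wf_w=f_u+f_v+\sum_lf_l-y .
\]
In particular $\Lambda_l\le1+b$. By Proposition~\ref{prop:dual}(3), $\Lambda_l>0$ and $\Lambda_*:=\Lambda_w-\sum_l1/\Lambda_l\ge0$. Eliminating the $f_l$ gives $\Lambda_*f_w=f_u+f_v-(1+\sum_l1/\Lambda_l)y$, so
\[
\Lambda_*\ge\frac{kb}{1+b}-2 .
\]

Let $\beta_0:=\min(1-d^{-1},d^{-2})/2$, and suppose that the first and third numbers in \eqref{eq:three} are below $\beta_0$. By \eqref{eq:rec} we have $\zeta_{v'v}\le\Lambda_{v'}+\delta\le2d+7$. Then \eqref{eq:gz} gives
\[
\zeta_{wv}\le g_v=\frac{\zeta_{v'v}}{1-\varrho(v,v')}\le C_0,
\]
where $C_0$ depends only on $d$. In the same way $\zeta_{wu}\le C_0$. By \eqref{eq:rec}, both $1/\zeta_{uw}$ and $1/\zeta_{vw}$ are at least $\Lambda_*-C_0$. If $k$ is large, it follows that $\varrho(u,v)\le C_0^2/(\Lambda_*-C_0)^2\le d^{-2}/2$.
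\end{proof}

\subsection{Proof of Proposition \ref{prop:decay}}

\emph{Step 1: two laws on paths.} For $i\sim j$, let $m_{ij}$ be the sum of $(G_{il}/G_{ii})^2$ over the vertices $l$ on the $j$-side of the edge. Then
\begin{equation}\label{eq:m}
m_{ij}=\zeta_{ij}^2\Big(1+\sum_{l\sim j,\,l\ne i}m_{jl}\Big).
\end{equation}
Let $\mathsf N(i)$ be the number of vertices at distance $n$ from $o$ whose path from $o$ contains $i$. For a vertex $i$ with $\dist(o,i)<n$ and $\mathsf N(i)>0$, and a child $j$ of $i$, set
\[
\pi(i,j):=\frac{m_{ij}}{1+\sum_{l\text{ child of }i}m_{il}},\qquad\bar\pi(i,j):=\frac{\mathsf N(j)}{\mathsf N(i)},\qquad h(i):=\sum_{j\text{ child of }i}\sqrt{\pi(i,j)\bar\pi(i,j)}\le1 .
\]

Let $o=v_0,v_1,\dots,v_n$ be a path. We have $\prod_{t<n}\bar\pi(v_t,v_{t+1})=1/\mathsf N(o)$. By \eqref{eq:m} and the bound $g_o^2(1+\sum_{l\sim o}m_{ol})=\sum_jG_{oj}^2\le\delta^{-2}$, we also have $G_{ov_n}^2\le\delta^{-2}\prod_{t<n}\pi(v_t,v_{t+1})$. Therefore
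\begin{equation}\label{eq:hell}
G_{ov_n}\le\frac{\sqrt{\mathsf N(o)}}{\delta}\prod_{t<n}\sqrt{\pi(v_t,v_{t+1})\bar\pi(v_t,v_{t+1})}.
\end{equation}

Let $\beta,c_1>0$ be constants chosen below. Call $v_t$ a \emph{forward defect} if $h(v_t)\le1-\beta$. Call it a \emph{backward defect} if it is a forward defect of the reversed path, with $v_n$ as the root. The numbers $\sqrt{\pi\bar\pi}/h$ are transition probabilities, and $\E\mathsf N(o)=d^n$. By \eqref{eq:hell}, the paths with at least $c_1n$ forward defects thus contribute at most
\[
\delta^{-1}d^{n/2}(1-\beta)^{c_1n}
\]
to the expectation in the proposition. By mass transport and the symmetry of $G$, the same bound holds for the paths with at least $c_1n$ backward defects.

By the Schwarz inequality, the remaining paths contribute at most $\delta^{-1}$ times the square root of their expected number. It thus suffices to show that this expected number is at most $Cd^n\e^{-cn}$.

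\emph{Step 2: the tree seen from a path.} Since the offspring law is Poisson, the expected number of paths of length $n$ from $o$ with a given property is $d^n$ times the probability of that property in the following model. Take a path $v_0,\dots,v_n$, and let each $v_t$ be the root of an independent Poisson$(d)$ Galton--Watson tree, its \emph{bush}. Almost sure statements on $T$, such as Lemma~\ref{lem:pattern}, remain true in this model.

Let $b_t(r)$ be $d^{-r}$ times the size of generation $r$ of the bush at $v_t$. Put $a_t:=d^{t-n}\mathsf N(v_t)$, and let $a'_t$ be the corresponding quantity for the reversed path. With $a_{n+1}=a'_{-1}=0$,
\begin{equation}\label{eq:a}
a_t=b_t(n-t)+a_{t+1}/d,\qquad a'_t=b_t(t)+a'_{t-1}/d .
\end{equation}
The function $\Psi_r(z):=\log\E\e^{zb_t(r)}$ satisfies $\Psi_0(z)=z$ and $\Psi_{r+1}(z)=d(\e^{\Psi_r(z/d)}-1)$. By induction, $\Psi_r(z)\le z+4z^2/(d-1)$ for small $z\ge0$, uniformly in $r$. The bushes are independent, so for some constant $C_1$,
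\begin{equation}\label{eq:suma}
\P\Big(\sum_{t}(a_t+a'_t)>C_1n\Big)\le C\e^{-cn}.
\end{equation}

The martingale $b_t(r)$ converges almost surely, and its limit is positive with positive probability. Hence there are $B_0,p_0>0$ with the following property. For every $\beta>0$ there is $r_0\ge2$ such that, with probability at least $p_0$, the root of the bush has exactly one child and
\begin{equation}\label{eq:bush}
B_0^{-1}\le b_t(r)\le B_0,\qquad|b_t(r)-b_t(r')|\le\beta\qquad\text{for all }r,r'\ge r_0 .
\end{equation}

Divide $v_{r_0},\dots,v_{n-r_0}$ into consecutive blocks of $\ell+3$ vertices. Call a block \emph{good} if it is an $(\ell,k)$-pattern and the bushes at $u',u,v,v'$ satisfy \eqref{eq:bush}. The blocks are good independently, with probability bounded below by a constant that does not depend on $\beta$. So we can fix $c_1>0$, independent of $\beta$, such that at least $3c_1n$ blocks are good with probability at least $1-C\e^{-cn}$. Put $B:=C_1/c_1$. By \eqref{eq:suma}, with probability at least $1-C\e^{-cn}$ there are at least $2c_1n$ good blocks on which $a_t+a'_t\le B$ throughout.

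We show next that each such block contains a defect if $\beta$ is small. The path then has at least $c_1n$ defects of one kind, which completes the proof.

\emph{Step 3: each such block contains a defect.} Suppose that one of them does not. The constants implicit below depend only on $d,\ell,B_0,B$.

At a vertex $v_t\in\{u',u,v,v'\}$, let $m^+_t$, $m^-_t$ and $m^0_t$ be the values of $m_{v_tj}$ for $j=v_{t+1}$, for $j=v_{t-1}$, and for the child $j$ in the bush. Since $h(v_t)>1-\beta$, the probability vectors
\[
\frac{(m^+_t,\ m^0_t,\ 1)}{1+m^+_t+m^0_t}\qquad\text{and}\qquad\frac{(a_{t+1}/d,\ b_t(n-t),\ 0)}{a_t}
\]
are within $\sqrt{2\beta}$ in total variation. The middle entry of the second vector is at least $1/(B_0B)$. Arguing in the same way for the reversed path, we get
\[
\frac{m^+_t}{m^0_t}=\frac{a_{t+1}}{d\,b_t(n-t)}+O(\sqrt\beta),\qquad\frac{m^-_t}{m^0_t}=\frac{a'_{t-1}}{d\,b_t(t)}+O(\sqrt\beta),\qquad\frac1{m^0_t}=O(\sqrt\beta).
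\]
With \eqref{eq:a} and \eqref{eq:bush}, this gives
\begin{equation}\label{eq:odds}
\frac{m^+_t}{1+m^0_t+m^-_t}=\frac{a_{t+1}}{d\,a'_t}+O(\sqrt\beta),\qquad\frac{m^-_t}{1+m^0_t+m^+_t}=\frac{a'_{t-1}}{d\,a_t}+O(\sqrt\beta).
\end{equation}

Let $(v_t,v_{t+l})$ be one of the pairs $(u',u)$, $(u,v)$, $(v,v')$. The bushes strictly between them have depth at most one. Hence $a_{t+1}=d^{1-l}a_{t+l}$ and $a'_{t+l-1}=d^{1-l}a'_t$. At each vertex strictly between them, the step along the path has $\bar\pi=1$ in both directions, and so $\pi\ge(1-\beta)^2$ in both directions. Multiplying the identities \eqref{eq:m} along the path in both directions, we obtain
\[
\varrho(v_t,v_{t+l})^2=\frac{m^+_t}{1+m^0_t+m^-_t}\cdot\frac{m^-_{t+l}}{1+m^0_{t+l}+m^+_{t+l}}\,\big(1+O(\beta)\big).
\]
By \eqref{eq:odds}, the right side equals
\[
\frac{d^{-l}a_{t+l}}{a'_t}\cdot\frac{d^{-l}a'_t}{a_{t+l}}+O(\sqrt\beta)=d^{-2l}+O(\sqrt\beta).
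\]
So all three numbers in \eqref{eq:three} are $O(\sqrt\beta)$. For a small $\beta$ that does not depend on $\delta$, this contradicts Lemma~\ref{lem:pattern}. \qed

\appendix

\section{Properties of $\Lambda$ and $G^\delta$}\label{app:tree}

We use freely that a uniform mark can be split into several independent uniform marks.

\begin{proof}[Proof of Proposition \ref{prop:dual}]
For a bounded equivariant $v\ge0$, let $\Phi(v):=\sup\{\cQ(f):|f_o|^2\le v_o\}$. By mass transport, $0\le\Phi(v)\le\E D_ov_o$. The function $\Phi$ is positively homogeneous, and taking direct sums shows that it is superadditive. Moreover $\Phi(1)=s(d,\theta)$. Indeed, appending to $f_o$ the coordinate $\pm(1-|f_o|^2)^{1/2}$, with independent signs, does not change $\cQ(f)$.

Thus $\Phi$ is concave and bounded near the interior point $1$ of the positive cone of $L^\infty$. By the Hahn--Banach theorem and homogeneity, there is a bounded linear functional $\lambda$ with $\lambda(1)=\Phi(1)$ and $\lambda(v)\ge\Phi(v)$ for all $v\ge0$. If $|f|\le1$, setting $f$ to zero on an event $\Omega$ changes $\cQ(f)$ by at most $2\E[(D_o+d)\one_\Omega]$. Hence
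\[
0\le\lambda(\one_\Omega)\le\Phi(1)-\Phi(\one_{\Omega^c})\le2\E[(D_o+d)\one_\Omega].
\]
So $\lambda$ has a density $\Lambda$. It satisfies (1), because $\lambda(F^2)\ge\Phi(F^2)\ge\cQ(F)$.

Now let $\Lambda$ be any function satisfying (1). The quadratic form $\cE_\Lambda$ is nonnegative, it tends to zero along every maximizing sequence $(f^n)$, and it is at most $C$ on functions $f'$ with $|f'|\le1$. By the Schwarz inequality and mass transport,
\[
\E\,f'_o\cdot\Big(\Lambda_of^n_o-\sum_{j\sim o}f^n_j+d\,\E f^n_o\Big)\longrightarrow0
\]
uniformly over $|f'|\le1$. This is (2).

It follows that $\Lambda_o$ is the limit in $L^1$ of $f^n_o\cdot(\sum_{j\sim o}f^n_j-d\,\E f^n_o)$, which proves uniqueness. Split $U$ into independent marks $U'$ and $U''$. There is a maximizing sequence that uses only $(T,\tau,U')$, and another that uses only $(T,\tau,U'')$. So $\Lambda$ is almost surely a function of each triple, and therefore of $(T,\tau)$. If $\theta=0$, the labels are independent marks, and the same argument removes them.

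To prove (3), fix $R$ and $\Delta$. Let $e_u$ be the smallest eigenvalue of $\Lambda-A_T$ restricted to the ball of radius $R$ around $u$. If $e_u<0$ and all degrees in this ball are at most $\Delta$, let $\varphi^u$ be the corresponding positive unit eigenvector. Otherwise let $\varphi^u=0$. With independent signs $\sigma_u$ taken from the marks, $F_o:=\sum_u\sigma_u\varphi^u(o)$ is a bounded equivariant function with mean zero. Averaging over the signs and using mass transport,
\[
0\le\cE_\Lambda(F)=\E\sum_u\varphi^u(o)\big((\Lambda-A_T)\varphi^u\big)(o)=\E\big[e_o\one(\varphi^o\ne0)\big].
\]
Hence $\varphi^o=0$ almost surely. Since $R$ and $\Delta$ are arbitrary, (3) follows.
\end{proof}

\begin{lemma}\label{lem:green}
Let $A$ be the adjacency matrix of a locally finite forest, and suppose that $\Lambda-A\succeq0$ on finitely supported functions. For $\delta>0$ define $G=(\Lambda+\delta-A)^{-1}$ as in Definition~\ref{def:green}. Put $g_i:=G_{ii}$, and for $i\sim j$ put $\zeta_{ij}:=G_{ij}/G_{ii}$ and $x_{ij}:=(\zeta_{ij}\zeta_{ji})^{1/2}$. These numbers are positive, and
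\begin{gather}
\frac1{g_i}=\Lambda_i+\delta-\sum_{j\sim i}\zeta_{ij},\qquad\frac1{\zeta_{ij}}=\Lambda_j+\delta-\sum_{l\sim j,\,l\ne i}\zeta_{jl},\label{eq:rec}\\
\zeta_{ji}=g_i(1-x_{ij}^2).\label{eq:gz}
\end{gather}
For every path $v_0,\dots,v_n$ we have $G_{v_0v_n}=g_{v_0}\prod_{t<n}\zeta_{v_tv_{t+1}}$.
\end{lemma}

\begin{proof}
On a finite forest, $\zeta_{ij}$ is the diagonal entry at $j$ of the Green function with $i$ removed. The product formula and \eqref{eq:rec} are then the Schur complement formula. All these quantities increase with the forest and are at most $1/\delta$, so the identities pass to the limit. Subtracting the equations in \eqref{eq:rec} gives $1/g_i=1/\zeta_{ji}-\zeta_{ij}$, which is \eqref{eq:gz}.
\end{proof}

The determinant identity in the next lemma is a form of the Ihara--Bass formula. For periodic trees a closely related identity appears in \cite{BBGSS24}.

\begin{lemma}\label{lem:bethe}
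Suppose that \eqref{eq:admissible} holds, and fix $\delta>0$ and $\Delta\ge1$. Let $S$ be obtained from $\Lambda+\delta-A_T$ by deleting the edges at all vertices of degree larger than $\Delta$, and setting $\Lambda=0$ at those vertices. Define $g$ and $x$ from $S^{-1}$ as in Lemma~\ref{lem:green}, with $x=0$ on the deleted edges. Then $g^{1/2}Sg^{1/2}=M[x]$. The numbers $g_i$ and $1-x_{ij}$, and the spectrum of $M[x]$, lie in $[c,1/c]$ for some $c=c(d,\delta,\Delta)>0$. Moreover,
\begin{equation}\label{eq:det}
\E(\log M[x])_{oo}=-\frac12\,\E\sum_{j\sim o}\log(1-x_{oj}^2).
\end{equation}
\end{lemma}

\begin{proof}
On the retained edges, \eqref{eq:gz} gives $\sqrt{g_ig_j}=x_{ij}/(1-x_{ij}^2)$ and $g_i\zeta_{ij}=x_{ij}^2/(1-x_{ij}^2)$. Together with \eqref{eq:rec}, this shows that $g^{1/2}Sg^{1/2}=M[x]$. The bounds follow from $\delta\preceq S\preceq C$, \eqref{eq:rec} and \eqref{eq:gz}.

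The inverse of $M[x]$ has entries $1$ on the diagonal and $x_{ij}$ on the edges. By mass transport, $Z\mapsto\E Z_{oo}$ is a trace on uniformly bounded equivariant operators on $\ell^2(T)$. Denoting derivatives in $\delta$ by a prime, we obtain
\[
\big(\E(\log M[x])_{oo}\big)'=\E\big(M[x]^{-1}M[x]'\big)_{oo}
=\E\sum_{j\sim o}\bigg[\Big(\frac{x_{oj}^2}{1-x_{oj}^2}\Big)'-x_{oj}\Big(\frac{x_{oj}}{1-x_{oj}^2}\Big)'\bigg]
=\E\sum_{j\sim o}\frac{x_{oj}x'_{oj}}{1-x_{oj}^2}.
\]
This is the derivative of the right side of \eqref{eq:det}. Both sides tend to zero as $\delta\to\infty$, because $x\le1/\delta$.
\end{proof}

\end{document}
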